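\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\bv{\mathbb V}
\newcommand\bw{\mathbb W}
\newcommand\bq{\mathbb Q}
\newcommand\bz{\mathbb Z}
\newcommand\fq{\mathbb F_q}
\newcommand\ql{\overline{\mathbb Q}_\ell}
\newcommand\qp{\overline{\mathbb Q}_p}
\newcommand\ce{\mathcal E}
\newcommand\co{\mathcal O}
\newcommand\fn{\mathfrak n}
\DeclareMathOperator\val{val}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
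\DeclareMathOperator\Rep{Rep}
\DeclareMathOperator\sym{Sym}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\gal{Gal}

\title[Maximally unipotent local systems are motivic]{Local systems over finite fields with maximally unipotent monodromy are motivic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bv$ be an irreducible $\ell$-adic local system with determinant of finite order on a smooth quasi-projective variety over a finite field. We prove that if $\bv$ has a maximally unipotent local monodromy, then it is of geometric origin, whatever its rank and whatever the dimension of the variety. The main step is a characteristic $p$ version of the factorization theorem of Langer and Simpson: a local system with almost simple monodromy group of rank at least two comes from a curve if the Drinfeld--Kedlaya bound is attained next to an interior slope of multiplicity one. No rigidity hypothesis is needed.
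\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The aim of this paper is to prove that a class of local systems of arbitrary rank, on varieties of arbitrary dimension over finite fields, are of geometric origin. Throughout, $X$ is a smooth, geometrically connected, quasi-projective variety over a finite field $\fq$ of characteristic $p$, and $k=\overline{\mathbb F}_q$. A \emph{local system} is a lisse $\ql$-sheaf, where $\ell\neq p$.

\begin{definition}
A local system $\bv$ on $X$ is \emph{of geometric origin} if, over some dense open $U\subseteq X_k$, it is a subquotient of $R^if_*\ql$ for a smooth proper morphism $f\colon Y\to U$.
\end{definition}

Over the complex numbers, Langer and Simpson \cite{LS} proved that integral rigid $\SL_3$-local systems on projective varieties are of geometric origin. Meng and Wu \cite{MW} extended this to the privileged local systems of Esnault and Groechenig \cite{EG}. Over a finite field no hypothesis of this kind should be necessary. Every irreducible local system with determinant of finite order is expected to be of geometric origin; see Drinfeld's question \cite[Question 1.4]{Dri}. On curves this is a theorem of Drinfeld and L.~Lafforgue \cite{Laf}. In higher dimension there is no Langlands correspondence to appeal to. The best result we know of is that of Krishnamoorthy and P\'al \cite{KP}, which together with \cite{Ked2} treats local systems of rank two with infinite monodromy at infinity.

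\begin{definition}
A local system $\bv$ of rank $r$ has \emph{maximally unipotent monodromy} if there are a smooth curve $Z\to X$ and a point at infinity of $Z$ at which the nilpotent monodromy operator of $\bv|_Z$ has a single Jordan block, of size $r$.
\end{definition}

Our first result extends the theorem of Krishnamoorthy and P\'al to all ranks.

\begin{theorem}\label{thm:mum}
Let $\bv$ be an irreducible local system on $X$ with determinant of finite order. If $\bv$ has maximally unipotent monodromy, then $\bv$ is of geometric origin.
\end{theorem}

We deduce this from a criterion in terms of slopes, which also applies when $X$ is projective. Fix an isomorphism $\iota\colon\ql\to\qp$. The \emph{slopes} of $\bv$ at a closed point $x$ are the valuations of the images under $\iota$ of the Frobenius eigenvalues at $x$, normalized so that the cardinality of the residue field has valuation one. On a dense open set they take constant values $s_1\leq\dots\leq s_r$, the \emph{generic slopes}. Drinfeld and Kedlaya \cite{DK} proved that $s_{i+1}-s_i\leq1$ when $\bv$ is irreducible.

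\begin{definition}
A local system $\bv$ \emph{comes from a curve} if there are a dominant \'etale morphism $g\colon X'\to X$ with $X'$ connected, a dominant morphism $h\colon X'\to C$ to a smooth curve, and a local system $\bw$ on $C$ such that $g^*\bv\cong h^*\bw$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\bv$ be a local system on $X$ with determinant of finite order. Assume that the identity component of its geometric monodromy group is almost simple of rank at least two and acts irreducibly. Suppose that for some $\iota$ and some $1<i<r$ the generic slopes satisfy
\[
s_{i-1}<s_i<s_{i+1}\qquad\text{and}\qquad\max(s_i-s_{i-1},\,s_{i+1}-s_i)=1 .
\]
Then $\bv$ comes from a curve, and it is of geometric origin.
\end{theorem}

In rank three we obtain a counterpart of the alternative ``curve or weight one'' on which \cite{LS} and \cite{MW} rest.

\begin{theorem}\label{thm:three}
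Let $\bv$ be a local system of rank $3$ on $X$ with trivial determinant and geometric monodromy group $\SL_3$. Let $L$ be the number field generated by the coefficients of its Frobenius characteristic polynomials. Assume that $[L_\lambda:\bq_p]\leq2$ for all $\lambda\mid p$, as is the case if $L$ is quadratic. Then at least one of the following holds.
\begin{enumerate}
\item $\bv$ comes from a curve, and it is of geometric origin.
\item After a twist by a character of $\gal(k/\fq)$, all Frobenius eigenvalues of $\bv$ are Weil integers of weight one, that is, Frobenius eigenvalues of abelian varieties.
\end{enumerate}
\end{theorem}

\begin{remark}
These results do not settle Drinfeld's question, even in rank three. In case (2) of Theorem~\ref{thm:three} we do not construct the expected abelian scheme. We also do not know whether the equality in Theorem~\ref{thm:main} can be weakened to $s_{i+1}-s_{i-1}>1$, which would remove the hypothesis on $L$. We prove nothing new about Simpson's conjecture over $\mathbb C$.
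\end{remark}

\subsection{Methods}
The model for Theorem~\ref{thm:main} is \cite[Theorem 5.1]{LS}: a complex variation of Hodge structure of type $(1,1,1)$ with Zariski-dense monodromy in $\SL_3$ projectively factors through an orbicurve. There the two components of the Higgs field are one-forms with vanishing wedge product, and one integrates the foliation they define.

In characteristic $p$ one again finds two forms with vanishing wedge product, but two difficulties arise. First, a function which is constant along a foliation is determined only up to $p$-th powers, so it need not have any bearing on the local system. Second, the coefficient field of the crystalline companion of $\bv$ is an arbitrary finite extension of $\bq_p$. There is one foliation for each embedding of its residue field, and it sees only the leading term in a uniformizer. We proceed as follows.

\begin{enumerate}
\item[Step $1$:] The slope filtration of the crystalline companion gives two extension classes $u$ and $v$ with vanishing cup product. They are linearly independent by D'Addezio's parabolicity theorem \cite{DA2}.
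\item[Step $2$:] To each class we attach a \emph{profile}, which measures its divisibility by $p$, and we follow the profiles along purely inseparable extensions. The vanishing of the cup product forces the two profiles to grow together. This produces an algebraic function $y$ such that adjoining $y^{1/p^n}$ makes $u$ divisible by $p^n$, for every $n$.
\item[Step $3$:] It follows that $u$ vanishes on the fibers of $y$. By Step $1$ applied to a fiber, this is possible only if $\bv$ has finite monodromy on the generic fiber.
\end{enumerate}

Step $2$ (Theorem~\ref{thm:cdf}) is the heart of the paper. It is a crystalline analogue of the Castelnuovo--de Franchis lemma, in the same spirit as the results of Bogomolov and Tschinkel \cite{BT} on symbols in $K_2$. The estimate in Lemma~\ref{lem:cup} is a quantitative form of the mechanism behind \cite{DK}. Proposition~\ref{prop:independent} is a variant of the local monodromy theorem of D'Addezio and van Hoften \cite{DvH}; we include a proof of the form we need.

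\subsection{Structure of the paper}
Section~\ref{sec:background} recalls what we use about $F$-isocrystals and introduces profiles. Step $1$ is carried out in Section~\ref{sec:reduction} and Step $2$ in Section~\ref{sec:cdf}. The three theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:examples} shows by examples that the hypotheses of Theorem~\ref{thm:main} on the rank and the slopes cannot be dropped.

\section{Background on $F$-isocrystals and their extensions}\label{sec:background}

\subsection{Companions and slopes}

\begin{theorem}\label{thm:facts}
Let $\bv$ be an irreducible local system on $X$ with determinant of finite order, and fix $\iota$.
\begin{enumerate}
\item $\bv$ is pure of weight zero. Its Frobenius eigenvalues are algebraic numbers which are units away from $p$, and the coefficients of its Frobenius characteristic polynomials generate a number field \cite{Laf,Del2}.
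\item There is an irreducible overconvergent $F$-isocrystal $\ce$ on $X$ with coefficients in $\qp$, unique up to isomorphism, whose characteristic polynomials match those of $\bv$ under $\iota$ \cite{Abe}, \cite[Theorem 0.1.1]{Ked2}.
\item If the arithmetic and geometric monodromy groups of $\bv$ both equal a connected semisimple group $G$, the same is true of $\ce$, with the same tautological representation \cite{DA1}.
\item Consecutive generic slopes of an irreducible overconvergent $F$-isocrystal differ by at most one. The slopes of $\bv$ at every closed point lie in $[s_1,s_r]$ \cite[Theorems 1.1.5 and 1.3.3]{DK}.
\end{enumerate}
\end{theorem}

On an open set $U$ where its slopes are constant, the convergent $F$-isocrystal $\ce|_U$ has an increasing slope filtration, whose graded piece $\gr_s$ is isoclinic of slope $s$ \cite[Corollary 4.2]{Ked1}.

\begin{theorem}[{\cite[Theorem 1.1.1]{DA2}}]\label{thm:parabolic}
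Let $\ce$ be a semisimple overconvergent $F$-isocrystal on $U$ with constant slopes. The geometric monodromy group of the underlying convergent isocrystal is the stabilizer of the slope filtration in the geometric monodromy group of $\ce$, and it is a parabolic subgroup.
\end{theorem}

The theorem is stated in \cite{DA2} without coefficients. The version with coefficients follows by restricting scalars and projecting to one factor.

\subsection{Isocrystals in coordinates}
Let $E/\bq_p$ be a finite extension with ring of integers $O_E$, uniformizer $\pi$, ramification index $e$ and residue degree $f$. For $x\in\frac1e\bz$ we write $\varpi^x=\pi^{ex}$, so that $\varpi^1$ is $p$ times a unit.

A \emph{framed ring} is a domain $R$ together with elements $t_1,\dots,t_d$ which make it a filtered union of \'etale $k[t_1^{\pm1},\dots,t_d^{\pm1}]$-algebras. Such a ring is normal, and $t_1,\dots,t_d$ is a $p$-basis. The main example is the separable closure $K$ of the function field of a variety over $k$, with any $p$-basis. A framed ring has a canonical $p$-adically complete flat lift over $W(k)[t^{\pm1}]$, with a Frobenius lift $\sigma$ such that $\sigma(t_i)=t_i^p$. Tensoring this lift with $O_E$ over $\bz_p$ gives a ring
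\[
\co_R=\prod_{\tau\in\bz/f}\co_{R,\tau},\qquad \co_{R,\tau}/\pi=R,
\]
and $O_E$-linear maps $\sigma\colon\co_{R,\tau}\to\co_{R,\tau+1}$ lifting Frobenius.

For a function or a continuous differential form on $\co_{R,\tau}[1/p]$, we write $\val$ for the largest $x$ such that it is $\varpi^x$ times an integral one. The map $\sigma$ preserves $\val$ on functions. On one-forms $\sigma^*$ is divisible by $p$, and $p^{-1}\sigma^*$ induces the inverse of the Cartier operator $\mathsf C$ modulo $\pi$.

An \emph{$F$-isocrystal over $R$} will mean a finite projective $\co_R[1/p]$-module $\mathcal M$ with an integrable connection $\nabla$ and a horizontal isomorphism $F\colon\sigma^*\mathcal M\to\mathcal M$. For $s\in\frac1e\bz$, let $D_s$ be the object with a horizontal generator on which $F$ acts by $\varpi^s$. For $0<b\leq1$ in $\frac1e\bz$ we put
\[
H_R(b)=\Ext^1(D_b,D_0).
\]
Lifting the generator of $D_b$, an extension is given by a closed one-form $\eta$ and a function $g$ with $\sigma^*\eta=\varpi^b\eta+dg$. For $\tau\in\bz$, let $\eta_\tau$ be $\varpi^{b\tau}$ times the $\tau$-component of $\eta$, and let $g_\tau$ be $\varpi^{b\tau}$ times the $(\tau+1)$-component of $g$. Then a \emph{cocycle} is a sequence $(\eta_\tau,g_\tau)_{\tau\in\bz}$ with $d\eta_\tau=0$ and
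\begin{equation}\label{eq:cocycle}
\sigma^*\eta_\tau=\eta_{\tau+1}+dg_\tau,\qquad(\eta_{\tau+f},g_{\tau+f})=\varpi^{bf}(\eta_\tau,g_\tau).
\end{equation}
The \emph{coboundaries} are the sequences $\partial h=(dh_\tau,\ \sigma h_\tau-h_{\tau+1})$, where $h_\tau\in\co_{R,\tau}[1/p]$ and $h_{\tau+f}=\varpi^{bf}h_\tau$.

\subsection{Profiles}

\begin{definition}
A \emph{profile} of slope $b$ is a function $x\colon\bz\to\frac1e\bz$ with $x_{\tau+f}=x_\tau+bf$ whose \emph{steps} $\varepsilon_\tau=x_{\tau+1}-x_\tau$ lie in $[0,1]$. A cocycle is \emph{bounded by $x$} if $\val\eta_\tau\geq x_\tau$ and $\val g_\tau\geq x_{\tau+1}$ for all $\tau$. A class in $H_R(b)$ \emph{admits $x$} if it is represented by a cocycle bounded by $x$.
\end{definition}

Every class admits the profile $b\tau-n$ for large $n$. The profiles of slope one are the functions $\tau+\text{constant}$.

\begin{lemma}\label{lem:profiles}
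Let $x$ be a profile of slope $b$.
\begin{enumerate}
\item A coboundary $\partial h$ is bounded by $x$ if and only if $\val h_\tau\geq x_{\tau+1}$ for all $\tau$.
\item A class which admits $x+n$ for all $n$ is zero. A nonzero class admits a largest profile.
\item Let $K$ be the separable closure of the fraction field of $R$. If a class in $H_R(b)$ admits $x$ over $K$, then it admits $x$ over $R$. In particular $H_R(b)\to H_K(b)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition is clearly sufficient. Conversely, suppose that $\val(\sigma h_\tau-h_{\tau+1})\geq x_{\tau+1}$ for all $\tau$, and that $\val h_\tau=c<x_{\tau+1}$ for some $\tau$. Then $\val h_{\tau+1}=c<x_{\tau+2}$. By induction $\val h_{\tau+f}=c$, which contradicts $b>0$.

(2) If $c+\partial h^{(n)}$ is bounded by $x+n$ for every $n$, then the $h^{(n)}$ converge by (1), and $c$ is a coboundary. So the profiles of a nonzero class are bounded above, and it remains to see that they are closed under taking maxima. Let $c$ and $c'=c+\partial h$ be bounded by $x$ and $x'$. Applying (1) to $\min(x,x')$, we can write $h=h'+h''$ with $\partial h'$ bounded by $x$ and $\partial h''$ bounded by $x'$. Then $c+\partial h'=c'-\partial h''$ is bounded by $\max(x,x')$.

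(3) The module $\co_{K,\tau}/\co_{R,\tau}$ is torsion-free, with reduction $K/R$. Frobenius is injective on $K/R$, because $R$ is normal and $K$ is separable over its fraction field. So $\sigma$ preserves the quotient valuation on $(\co_K/\co_R)[1/p]$. Let $c$ be a cocycle over $R$, and suppose that $c+\partial h$ is bounded by $x$ over $K$. The argument of (1) applies to the image of $h$ in this quotient. It gives $h=h'+h''$, with $h'$ defined over $R$ and $\val h''_\tau\geq x_{\tau+1}$. Then $c+\partial h'$ is defined over $R$ and is bounded by $x$. The last assertion follows from (2).
\end{proof}

For a cocycle bounded by $x$, we put $\eta^\circ_\tau=\varpi^{-x_\tau}\eta_\tau$, and we write $\bar\eta_\tau\in\Omega^1_R$ for its reduction modulo $\pi$. By Lemma~\ref{lem:profiles}(1), the class and the profile determine $\eta^\circ_\tau$ modulo $\varpi^{\varepsilon_\tau}$. In particular they determine $\bar\eta_\tau$ when $\varepsilon_\tau>0$.

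\begin{remark}\label{rem:framing}
Over $K$ these notions do not depend on the framing. Two framings give two Frobenius lifts $\sigma,\sigma'$ on the same Cohen ring, and the corresponding Frobenius structures are compared by Taylor's formula. This leaves $\eta_\tau$ unchanged. Since $\sigma\equiv\sigma'$ modulo $p$, it changes $g_\tau$ by a term of valuation at least $\val\eta_\tau+1\geq x_{\tau+1}$.
\end{remark}

Finally, for $u\in H_R(1)$ and $v\in H_R(b)$, we write $u\cup v=0$ if there is an $F$-isocrystal with a filtration whose graded pieces are $D_0,D_1,D_{1+b}$ and whose two successive extensions are $u$ and $v\otimes D_1$. If $\mathcal M_u$ is the extension defined by $u$, this says that $v\otimes D_1$ lifts to $\Ext^1(D_{1+b},\mathcal M_u)$, so it is a linear condition on $v$. The object $\sym^2\mathcal M_u$ shows that $u\cup u=0$.

\section{Reduction to a pair of extension classes}\label{sec:reduction}

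In this section $\ce$ is an overconvergent $F$-isocrystal on $X$ whose arithmetic and geometric monodromy groups both equal a connected semisimple group $G$. We assume that $X$ is affine and \'etale over a split torus, and that $\ce$ has constant slopes. We take the coefficient field $E$ large, and in particular such that all slopes lie in $\frac1e\bz$. Let $K$ be a separable closure of the function field of $X$, and let $\widetilde R\subseteq K$ be the ring of functions on the universal cover of $X$. Both are framed rings.

\subsection{Classes coming from the slope filtration}
Unit-root $F$-isocrystals correspond to representations of $\pi_1(X)$, and they become trivial over $\widetilde R$ \cite{Crew}. Hence
\[
\mathcal M\longmapsto\bigoplus_s\Hom_{\widetilde R}(D_s,\gr_s\mathcal M)
\]
is a fiber functor on the Tannakian category generated by the convergent $F$-isocrystal underlying $\ce$. We use it to realize $G$ as a group over $E$, which we may assume is split. Placing slope $s$ in degree $-s$ defines a rational cocharacter $\nu$ of $G$. Let $P=M\ltimes N$ be the stabilizer of the slope filtration, where $M$ is the centralizer of $\nu$. The Lie algebra $\fn$ of $N$ is graded in positive degrees. The Tannaka group of the convergent category is contained in $P$, and by Theorem~\ref{thm:parabolic} it has the same dimension. So this category is $\Rep(P)$.

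We choose a maximal torus and positive roots for which $\nu$ is dominant. Then
\begin{equation}\label{eq:dk}
\alpha(\nu)\leq1\quad\text{for every simple root }\alpha.
\end{equation}
This follows from Theorem~\ref{thm:facts}(4), applied to an irreducible representation whose highest weight is a positive multiple of the fundamental weight of $\alpha$.

Let $R$ be a framed ring containing $\widetilde R$. A filtered fiber functor on $\Rep(G)$ over an affine scheme can be split \cite{Zie}. So we may identify the objects of $\Rep(G)$ over $\co_R[1/p]$ with their associated graded objects, compatibly with tensor products. Then $\nabla=d+A$ with $A\in\fn\otimes\Omega^1$, and $F$ differs from the graded Frobenius by an element of $N(\co_R[1/p])$. The same formulas attach an $F$-isocrystal over $R$ to any graded representation of $\fn$, compatibly with base change. In particular, a linear form $\chi$ on the degree $b$ part $\fn^{\mathrm{ab}}_b$ of $\fn/[\fn,\fn]$ defines a two-dimensional graded representation, and hence a class
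\[
\xi(\chi)\in H_R(b).
\]

\begin{proposition}\label{prop:independent}
The $E$-linear map $\xi\colon(\fn^{\mathrm{ab}}_b)^\vee\to H_K(b)$ is injective.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:profiles}(3) it is enough to prove this over $\widetilde R$. Let $Q$ be the representation of $P$ on the affine functions on $\fn^{\mathrm{ab}}_b$, where $N$ acts by translations. It is an extension of $(\fn^{\mathrm{ab}}_b)^\vee$ by the constants, and $Q^N$ consists of the constants. It corresponds to an extension
\[
0\to D_0\to\mathcal Q\to\mathcal A\to0
\]
on $X$, with $\mathcal A$ isoclinic of slope $b$. The class $\xi(\chi)$ is the pullback of this extension along $\chi\colon D_b\to\mathcal A_{\widetilde R}$. Since $\Hom(D_b,D_0)=0$, the kernel of $\xi$ is $\Hom_{\widetilde R}(D_b,\mathcal Q)$. This space is stable under $\pi_1(X)$, so it corresponds to a subobject $\mathcal Z\subseteq\mathcal A$. The inclusion of $\mathcal Z$ lifts uniquely to $\mathcal Q$ over $\widetilde R$. By uniqueness the lift is invariant under $\pi_1(X)$, and so it is defined on $X$.

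We obtain a subrepresentation of $Q$ which meets $Q^N$ trivially. Since $N$ is unipotent, it is zero.
\end{proof}

\subsection{A vanishing cup product}

\begin{proposition}\label{prop:pair}
Suppose that $G$ is almost simple of rank at least two, that $\ce$ is irreducible, and that its slopes satisfy the condition of Theorem~\ref{thm:main}. Then there are $0<b\leq1$ and linearly independent forms $\chi\in(\fn^{\mathrm{ab}}_1)^\vee$ and $\chi'\in(\fn^{\mathrm{ab}}_b)^\vee$ such that $\xi(\chi)\cup\xi(\chi')=0$.
\end{proposition}

\begin{proof}
It is enough to find $\chi$, $\chi'$ and a linear form $\theta$ on the degree $1+b$ part of $\fn$ such that
\begin{equation}\label{eq:heis}
\theta([S,T])=\chi(S)\chi'(T)-\chi(T)\chi'(S)\qquad(S,T\in\fn).
\end{equation}
Indeed, $\chi,\chi',\theta$ are then the entries of a graded representation of $\fn$ by strictly upper triangular $3\times3$ matrices, and this gives the required filtered $F$-isocrystal.

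Let $W$ be the irreducible representation of $G$ corresponding to $\ce$. After replacing $W$ by its dual if necessary, we have a one-dimensional graded piece $W_c=Ew$ which is not the lowest one, and the next nonzero piece above it is $W_{c+1}$.

Call a root of $\fn$ \emph{indecomposable} if its root space is not contained in $[\fn,\fn]$. Equivalently, its expansion contains exactly one simple root outside $M$, with coefficient one. For each simple root $\gamma$ outside $M$, the indecomposable roots containing $\gamma$ span an irreducible representation $\fn(\gamma)$ of $M$. These spaces generate $\fn$, and their degrees are at most one by \eqref{eq:dk}. We write $e_\alpha$ for root vectors.

Since $W$ is irreducible, $W^{\fn}$ is the highest graded piece of $W$, and $\fn W$ is the sum of all the pieces but the lowest. So there are indecomposable roots $\alpha$ and $\beta$ and a weight vector $w'$ with
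\[
e_\alpha w\neq0,\qquad e_\beta w'=w.
\]
Necessarily $\alpha(\nu)=1$.

\textbf{Case $1$: we can choose $\alpha\neq\beta$.} Put $b=\beta(\nu)$, and let $\chi$ and $\chi'$ be the coefficients of $e_\alpha$ and $e_\beta$. Choose a weight vector $\phi\in W^\vee$ with $\phi(e_\alpha w)=1$, and put $\theta(S)=\phi(Sw')$. We claim that $\phi(STw')=\chi(S)\chi'(T)$ for all root vectors $S,T\in\fn$, which gives \eqref{eq:heis}. Both sides vanish unless the two roots add up to $\alpha+\beta$. In that case the degree of $T$ is $1$ or $b$, so the degree of $Tw'$ lies in $[c,c+1)$. Hence $Tw'=\chi'(T)w$, and the claim follows.

\textbf{Case $2$: the only choice is $\alpha=\beta$.} The kernel of $S\mapsto Sw$ on $\fn$ is stable under $M$. So this map is injective on the space $\fn(\gamma)$ containing $e_\alpha$, and that space must be a line. Thus $\alpha$ is a simple root orthogonal to all roots of $M$. Since $G$ is almost simple of rank at least two, $\alpha$ has a neighbor $\alpha'$ in the Dynkin diagram, and $\alpha'$ is not a root of $M$. We take $b=\alpha'(\nu)$, and we let $\chi,\chi',\theta$ be the coefficients of $e_\alpha$, $e_{\alpha'}$ and $[e_\alpha,e_{\alpha'}]$.
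\end{proof}

\section{A Castelnuovo--de Franchis lemma for extension classes}\label{sec:cdf}

In this section $K$ is the separable closure of the function field of a variety over $k$. If $K'$ is obtained from $K$ by adjoining the $p$-th roots of some of the $t_i$, we frame $K'$ by these roots and the remaining $t_i$. Then $\co_K\subseteq\co_{K'}$, compatibly with $\sigma$.

\begin{theorem}\label{thm:cdf}
Let $u\in H_K(1)$ and $v\in H_K(b)$ be nonzero classes with $u\cup v=0$. If $b=1$, assume that they are linearly independent over $E$. Let $z$ be the largest profile of $u$. Then there is $y\in K\setminus K^p$ with the following property. For any framing with $t_1=y$ and every $n\geq0$, the class $u$ admits the profile $z+n$ over $K(y^{1/p^n})$.
\end{theorem}

The proof needs three lemmas. From now on, unless we say otherwise, $\eta^\circ_\tau$ and $\bar\eta_\tau$ are formed with the largest profile.

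\subsection{The largest profile}
Consider a cocycle bounded by a profile $x$. Dividing \eqref{eq:cocycle} by $\varpi^{x_{\tau+1}}$ and reducing modulo $\pi$, we find
\begin{equation}\label{eq:cartier}
\mathsf C(\bar\eta_{\tau+1})=\begin{cases}c_\tau\,\bar\eta_\tau&\text{if }\varepsilon_\tau=1,\\0&\text{if }\varepsilon_\tau<1.\end{cases}
\end{equation}
Here the constants $c_\tau\in k^\times$ come from the unit $p/\varpi^1$ and do not depend on the cocycle.

\begin{lemma}\label{lem:nonzero}
If $x$ is the largest profile of a nonzero class in $H_K(b)$, then $\bar\eta_\tau\neq0$ whenever $\varepsilon_\tau>0$.
\end{lemma}

\begin{proof}
Let $S$ be the set of $\tau$ with $\varepsilon_\tau>0$ and $\bar\eta_\tau=0$. Define $x'$ by raising $x$ by $1/e$ on $S$, so that $x'_\tau\leq x_{\tau+1}$ for all $\tau$. A step of $x'$ could exceed one only if $\varepsilon_\tau=1$, $\tau\notin S$ and $\tau+1\in S$, which \eqref{eq:cartier} rules out. So $x'$ is a profile.

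We have $\val\eta_\tau\geq x'_\tau$, and therefore $\val dg_\tau\geq x'_{\tau+1}$ by \eqref{eq:cocycle}. If $\tau+1\in S$, it follows that the reduction of $\varpi^{-x_{\tau+1}}g_\tau$ is a $p$-th power. So there is $h_\tau$ with $\val h_\tau\geq x_{\tau+1}$ and $\val(g_\tau+\sigma h_\tau)\geq x'_{\tau+1}$. Put $h_\tau=0$ for the other $\tau$. Then $(\eta,g)+\partial h$ is bounded by $x'$. As $x$ is the largest profile, $S$ is empty.
\end{proof}

\begin{lemma}\label{lem:move}
Let $x$ be the largest profile of a nonzero class in $H_K(b)$.
\begin{enumerate}
\item Over $K''=K^{1/p}$ the largest profile is $x''_\tau=x_{\tau+1}$. When $\varepsilon_{\tau+1}>0$, the isomorphism $K''\to K$ given by $a\mapsto a^p$ carries $\bar\eta''_\tau$ to $\bar\eta_{\tau+1}$.
\item Let $K'$ be obtained by adjoining the $p$-th roots of some of the $t_i$. Let $x'$ be the largest profile over $K'$, and put $\delta_\tau=x'_\tau-x_\tau$. Then over $K'$ we have
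\[
\eta^\circ_\tau\equiv\varpi^{\delta_\tau}\eta'^{\circ}_\tau\pmod{\varpi^{\varepsilon_\tau}}
\qquad\text{and}\qquad
\delta_\tau=\min(\varepsilon_\tau,\ \val_{K'}\eta^\circ_\tau),
\]
where $\val_{K'}$ is the valuation of the pullback of a form to $\co_{K'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $\sigma$ is an isomorphism $\co_{K'',\tau}\to\co_{K,\tau+1}$. It carries $(\eta_\tau,g_\tau)$ to
\[
(\sigma^*\eta_\tau,\ \sigma g_\tau)=(\eta_{\tau+1},g_{\tau+1})+(dg_\tau,\ \sigma g_\tau-g_{\tau+1}).
\]
Up to a coboundary, this is the original cocycle with the index shifted by one.

(2) We have $x\leq x'\leq x''$, so $0\leq\delta_\tau\leq\varepsilon_\tau$. A cocycle bounded by $x'$ is also bounded by $x$, so the congruence follows from Lemma~\ref{lem:profiles}(1). If $\delta_\tau<\varepsilon_\tau$, then the step $\varepsilon'_\tau=\varepsilon_\tau-\delta_\tau+\delta_{\tau+1}$ is positive. Lemma~\ref{lem:nonzero} then gives $\val\eta'^{\circ}_\tau=0$, and so $\val_{K'}\eta^\circ_\tau=\delta_\tau$.
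\end{proof}

\subsection{The cup product}
We write $(\omega_\tau,a_\tau)$ for a cocycle representing $u$ and bounded by its largest profile $z_\tau=z_0+\tau$. We write $(\eta_\tau,g_\tau)$ for a cocycle representing $v$ and bounded by its largest profile $x$. From now on $\varepsilon_\tau$ denotes the steps of $x$.

\begin{lemma}\label{lem:cup}
If $u\cup v=0$, then $\omega^\circ_\tau\wedge\eta^\circ_\tau\equiv0\pmod{\varpi^{\varepsilon_\tau}}$ for all $\tau$.
\end{lemma}

\begin{proof}
In the filtered $F$-isocrystal which witnesses $u\cup v=0$, choose a basis inducing the two given cocycles. In the indexing of \eqref{eq:cocycle} it reads
\begin{align*}
\nabla m_{1,\tau}&=m_0\,\omega_\tau,&Fm_{1,\tau}&=m_{1,\tau+1}+a_\tau m_0,\\
\nabla m_{2,\tau}&=m_{1,\tau}\,\eta_\tau+m_0\,\theta_\tau,&Fm_{2,\tau}&=m_{2,\tau+1}+g_\tau m_{1,\tau+1}+l_\tau m_0,
\end{align*}
where $\theta_{\tau+f}=\varpi^{(1+b)f}\theta_\tau$. The integrability of $\nabla$ and the horizontality of $F$ give
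\[
d\theta_\tau=-\omega_\tau\wedge\eta_\tau,\qquad
\sigma^*\theta_\tau-\theta_{\tau+1}-dl_\tau=g_\tau\,\omega_{\tau+1}-a_\tau\,\sigma^*\eta_\tau .
\]
The last expression has valuation at least $z_\tau+1+x_{\tau+1}$.

Every one-form can be written uniquely as $\sum_{I,j}\sigma(c_{I,j})\,t^I\,d\log t_j$ with $I\in\{0,\dots,p-1\}^d$. Let $\psi$ send it to $p^{-1}\sum_jc_{0,j}\,d\log t_j$. Then $\psi\sigma^*$ is the identity, $\psi$ takes exact forms to exact forms, and $\psi$ lowers valuations by at most one. So, modulo exact forms, $\theta_\tau-\psi\theta_{\tau+1}$ has valuation at least $z_\tau+x_{\tau+1}$. Now apply $\psi^i$ to the same statement at $\tau+i$, and sum over $0\leq i<n$. Since $z_{\tau+i}=z_\tau+i$ and $x$ is nondecreasing, we find that modulo exact forms
\[
\val(\theta_\tau-\psi^n\theta_{\tau+n})\geq z_\tau+x_{\tau+1}.
\]
The valuation of $\psi^n\theta_{\tau+n}$ is at least $bn$ minus a constant. Taking $n$ large gives $\val d\theta_\tau\geq z_\tau+x_{\tau+1}$, which is the assertion.
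\end{proof}

By Lemma~\ref{lem:nonzero}, every $\bar\omega_\tau$ is nonzero, and so is $\bar\eta_\tau$ when $\varepsilon_\tau>0$. For such $\tau$, Lemma~\ref{lem:cup} therefore gives a unit $\rho_\tau\in\co_{K,\tau}$ with
\begin{equation}\label{eq:ratio}
\eta^\circ_\tau\equiv\rho_\tau\,\omega^\circ_\tau\pmod{\varpi^{\varepsilon_\tau}}.
\end{equation}
We call its reduction $r_\tau=\bar\eta_\tau/\bar\omega_\tau\in K^\times$ the \emph{ratio} at $\tau$. We say that the pair $(u,v)$ is \emph{degenerate} if $b=1$ and $r_{\tau+1}=r_\tau^p$ for all $\tau$.

\subsection{Proof of Theorem~\ref{thm:cdf}}

\textbf{Reduction to a nondegenerate pair.}
Suppose that $b=1$. The classes in $Eu\oplus Ev$ which admit the profile $\tau\mapsto\tau$ form an $O_E$-module $\Lambda$. It spans $Eu\oplus Ev$, and it contains no $E$-line by Lemma~\ref{lem:profiles}(2), so it is a lattice. We may rescale $u$, and since $u\cup u=0$ we may replace $v$ by any element of $Eu\oplus Ev$ outside $Eu$. So we may assume that $u,v$ is a basis of $\Lambda$.

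This pair is not degenerate. Otherwise $r_\tau^{p^f}=r_\tau$, and the $r_\tau$ are the images in $\co_{K,\tau}/\pi$ of a single element $c\in O_E$. Then all the reduced forms of $v-cu$ for the profile $\tau\mapsto\tau$ vanish. Lemma~\ref{lem:nonzero} gives $v-cu\in\pi\Lambda$, a contradiction.

\textbf{The choice of $y$.}
We claim that some ratio is not a $p$-th power. Suppose that all of them are, and take $\tau$ with $\varepsilon_{\tau+1}>0$. By \eqref{eq:cartier} for $u$,
\[
\mathsf C(\bar\eta_{\tau+1})=r_{\tau+1}^{1/p}\,c_\tau\,\bar\omega_\tau\neq0 .
\]
By \eqref{eq:cartier} for $v$, we get $\varepsilon_\tau=1$ and $r_\tau=r_{\tau+1}^{1/p}$. By descending induction and periodicity this holds for all $\tau$, so the pair is degenerate. This proves the claim.

Fix $\tau_0$ such that $y=r_{\tau_0}\notin K^p$. By Remark~\ref{rem:framing} we may pass to a framing with $t_1=y$. Since $\bar\omega_{\tau_0}$ and $\bar\eta_{\tau_0}=y\,\bar\omega_{\tau_0}$ are both closed, $\bar\omega_{\tau_0}$ is a multiple of $dy$.

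\textbf{Adjoining one root of $y$.}
Consider the tower
\[
K\ \subseteq\ K'=K(y^{1/p})\ \subseteq\ K''=K^{1/p}.
\]
We use primes for profiles, steps and ratios over $K'$ and $K''$. By Lemma~\ref{lem:move}(1), the largest profiles of $u$ over these three fields are $z$, $z+j$ and $z+1$, for some constant $j\in[0,1]$. The form $\bar\omega_{\tau_0}$ vanishes in $\Omega^1_{K'}$, so $j>0$ by Lemma~\ref{lem:move}(2). We will show that $j=1$.

Lemma~\ref{lem:move}(2) for $u$ says that $\min(1,\val_{K'}\omega^\circ_\tau)=j$ for every $\tau$. By \eqref{eq:ratio} and Lemma~\ref{lem:move}(2) for $v$, we obtain
\begin{equation}\label{eq:first}
\delta_\tau=x'_\tau-x_\tau=\min(\varepsilon_\tau,\,j).
\end{equation}
The same argument applies to the extension $K'\subseteq K''$. Since $x''_\tau-x'_\tau=\varepsilon_\tau-\delta_\tau$, it gives
\begin{equation}\label{eq:second}
\varepsilon_\tau-\delta_\tau=\min(\varepsilon'_\tau,\,1-j),\qquad\text{where }\ \varepsilon'_\tau=\varepsilon_\tau-\delta_\tau+\delta_{\tau+1}.
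\end{equation}

Assume that $j<1$, and take $\tau$ with $\varepsilon_{\tau+1}>0$. Then $\delta_{\tau+1}>0$ by \eqref{eq:first}, so \eqref{eq:second} forces $\varepsilon_\tau-\delta_\tau=1-j>0$. By \eqref{eq:first} again, $\delta_\tau=j$ and $\varepsilon_\tau=1$. By descending induction all steps of $x$ equal one, so $b=1$. Now \eqref{eq:ratio} holds modulo $\varpi^1$. Pulling it back to $K'$ and dividing by $\varpi^j$ gives
\[
\eta'^{\circ}_\tau\equiv\rho_\tau\,\omega'^{\circ}_\tau\pmod{\varpi^{1-j}},
\]
so $r'_\tau=r_\tau$. In the same way $r''_\tau=r'_\tau$, because $1-j<1$. But $(r''_\tau)^p=r_{\tau+1}$ by Lemma~\ref{lem:move}(1). Hence the pair is degenerate, a contradiction. So $j=1$.

\textbf{Iteration.}
Since $j=1$, formula \eqref{eq:first} shows that $u$ and $v$ both have the same largest profile over $K'$ as over $K''$. So their reduced forms over $K''$ are the pullbacks of those over $K'$, and
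\[
r'_\tau=r''_\tau=r_{\tau+1}^{1/p}.
\]
Thus the pair is still nondegenerate over $K'$, and its ratio at $\tau_0-1$ is $y^{1/p}$, the first coordinate of $K'$. The previous step therefore applies to $(K',y^{1/p})$. By induction, the largest profile of $u$ over $K(y^{1/p^n})$ is $z+n$. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may replace $X$ by any connected variety \'etale over it, regarded over its field of constants. Let $G$ be the identity component of the geometric monodromy group. As $G$ acts irreducibly and $\det\bv$ has finite order, $G$ is also the identity component of the arithmetic monodromy group. So we may assume that both groups equal $G$, and that the image of $\pi_1(X)$ is torsion-free. We may also assume that $d=\dim X\geq2$, and that the companion $\ce$ of $\bv$ satisfies the assumptions of Section~\ref{sec:reduction}.

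Take $\chi$ and $\chi'$ as in Proposition~\ref{prop:pair}. By Proposition~\ref{prop:independent}, the classes $u=\xi(\chi)$ and $v=\xi(\chi')$ satisfy the hypotheses of Theorem~\ref{thm:cdf}. Let $y\in K$ be the resulting element, and extend it to a $p$-basis $y,t_2,\dots,t_d$. After replacing $X$ again, these functions define an \'etale map from $X$ to a torus. Let $C$ be a smooth curve whose function field is the algebraic closure of $\fq(y)$ in $\fq(X)$. After shrinking $X$ and $C$, the function $y$ factors through a smooth surjective morphism $h\colon X\to C$ with geometrically connected fibers.

\textbf{The class $u$ vanishes on every closed fiber.}
Let $Y$ be a closed fiber of $h$. Let $R\subseteq K$ be the strict henselization of $X$ at the generic point of $Y$, and let $\kappa$ be its residue field. Then $R$ contains $\widetilde R$, so $u$ is defined over $R$. The field $\kappa$ is a separable closure of the function field of $Y$, framed by $t_2,\dots,t_d$, and $y$ maps to a constant $c\in k^\times$.

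By Theorem~\ref{thm:cdf} and Lemma~\ref{lem:profiles}(3), the class $u$ admits the profile $z+n$ over $R_n=R[y^{1/p^n}]$. Sending $y^{1/p^n}$ to the Teichm\"uller lift of $c^{1/p^n}$ defines a homomorphism $\co_{R_n}\to\co_\kappa$ which commutes with $\sigma$. Its restriction to $\co_R$ does not depend on $n$. So the image of $u$ in $H_\kappa(1)$ admits $z+n$ for all $n$, and it is zero by Lemma~\ref{lem:profiles}(2).

\textbf{The local system is trivial on the geometric generic fiber.}
Suppose that it is not. Its monodromy group there is then an infinite normal subgroup of $G$, so it equals $G$. Hence the adjoint local system $\mathfrak g$ is irreducible on the geometric generic fiber, and $R^{2d-2}h_!\End(\mathfrak g)$ has rank one on a dense open subset of $C$. Let $Y$ be a closed fiber over this subset. The sheaf $\mathfrak g|_Y$ is pure, hence geometrically semisimple \cite[Th\'eor\`eme 3.4.1]{Del1}, and so it is geometrically irreducible. The Lie algebra of the geometric monodromy group of $\bv|_Y$ is a subrepresentation of it. This Lie algebra is nonzero because the monodromy is nontrivial and torsion-free. So $\bv|_Y$ has geometric monodromy group $G$, and by Theorem~\ref{thm:facts}(3) so does $\ce|_Y$.

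Section~\ref{sec:reduction} therefore applies to $\ce|_Y$, with the same $\nu$ and $\fn$. The image of $u$ in $H_\kappa(1)$ is the class $\xi(\chi)$ formed on $Y$. It is nonzero by Proposition~\ref{prop:independent}, which is a contradiction.

\textbf{Conclusion.}
The restriction of $\bv$ to the generic fiber is thus pulled back from a representation of the absolute Galois group of $\fq(C)$. This representation is unramified on $C$, because $h$ is smooth and surjective. Hence $\bv\cong h^*\bw$ for an irreducible local system $\bw$ on $C$ with trivial determinant.

Returning to the original $X$, we have $g^*\bv\cong h^*\bw$ for a dominant \'etale morphism $g$. By \cite{Laf}, $\bw$ is of geometric origin. Over a dense open set where $g$ is finite, $\bv$ is a summand of $g_*h^*\bw$, so $\bv$ is of geometric origin too.
\end{proof}

\begin{remark}
The hypothesis on the slopes was used only through \eqref{eq:heis}. So the conclusion also holds whenever there are adjacent simple roots $\alpha,\alpha'$ with $\alpha(\nu)=1$ and $\alpha'(\nu)>0$.
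\end{remark}

To pass from local monodromy to slopes we use a standard form of Deligne's integrality argument.

\begin{lemma}\label{lem:boundary}
Let $\bw$ be a local system on a smooth affine curve $Z$, all of whose slopes are at least $s$. Then at each point at infinity, the slopes of Frobenius on the inertia invariants are at least $s$.
\end{lemma}

\begin{proof}
After a constant twist we may assume that $s=0$. Then the $L$-function of $\bw$ has $\iota$-integral coefficients. The eigenvalues on $H^0(Z_k,\bw)$ and $H^2_c(Z_k,\bw)(1)$ are $\iota$-integral, since these are a geometrically constant subsheaf and quotient of $\bw$. By the trace formula, the eigenvalues on $H^1_c(Z_k,\bw)$ are $\iota$-integral as well. We conclude by the exact sequence $H^0(Z_k,\bw)\to\bigoplus_z\bw^{I_z}\to H^1_c(Z_k,\bw)$, where $z$ runs over the geometric points at infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mum}]
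If $r=1$, then $\bv$ has finite monodromy. So assume that $r\geq2$. The identity component $G$ of the geometric monodromy group is semisimple \cite[Corollaire 1.3.9]{Del1}. Its Lie algebra contains the monodromy operator $\mathsf N$, which has a single Jordan block, so $G$ acts irreducibly. Moreover $G$ is almost simple. Otherwise the representation would be a tensor product of representations of dimensions $r_1,r_2\geq2$, and the Jordan blocks of $\mathsf N$ would have size at most $r_1+r_2-1<r$.

\textbf{Case $1$: $G$ has rank one.} On a finite \'etale cover we have $\bv\cong\sym^{r-1}\bw$, where $\bw$ is irreducible of rank two and has infinite monodromy at infinity. A constant twist of $\bw$ has determinant $\ql(-1)$. By \cite[Corollary 1.3]{KP}, such a local system is a summand of the first cohomology of an abelian scheme over a dense open set, provided that all its crystalline companions exist. They do exist by Theorem~\ref{thm:facts}(2). So $\bv$ is of geometric origin.

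\textbf{Case $2$: $G$ has rank at least two.} Then $r\geq3$. After replacing the curve $Z$ by a finite cover, inertia acts unipotently at the given point at infinity. The invariants of $\bv$ there form the line $\ker\mathsf N$, on which Frobenius has some slope $s$. On the line $\operatorname{coker}\mathsf N$ it has slope $s+r-1$. Applying Lemma~\ref{lem:boundary} and Theorem~\ref{thm:facts}(4) to $\bv$ and to $\bv^\vee$, we get $s_1\leq s$ and $s+r-1\leq s_r$. Since consecutive generic slopes differ by at most one, they all differ by exactly one. Theorem~\ref{thm:main} now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Suppose first that $s_3-s_1>1$ for some $\iota$, and let $\lambda$ be the place of $L$ defined by $\iota$. By Theorem~\ref{thm:facts}(4) the three generic slopes are distinct. Every conjugate of the companion $\ce$ under $\gal(\qp/L_\lambda)$ has the same characteristic polynomials as $\ce$. So it is isomorphic to $\ce$, by an isomorphism which is unique up to a scalar. Scalars act trivially on $(\gr_{s_i}\ce)^\vee\otimes\gr_{s_{i+1}}\ce$, so this object descends to an $F$-isocrystal of rank one with coefficients in $L_\lambda$. Forgetting the coefficients, we obtain an isoclinic $F$-isocrystal of rank $[L_\lambda:\bq_p]\leq2$ and slope $s_{i+1}-s_i$. Hence both gaps lie in $\{\frac12,1\}$. Their sum exceeds one, so one of them equals one, and Theorem~\ref{thm:main} gives (1).

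Now suppose that $s_3-s_1\leq1$ at every place $\lambda\mid p$, and put $m_\lambda=(s_1+s_3)/2$. By purity, $L$ is a CM field or is totally real, and $m_{\bar\lambda}=-m_\lambda$. Normalize valuations so that $q$ has valuation one. For a suitable $n\geq1$ there is $a\in L^\times$, a unit away from $p$, with valuation $-nm_\lambda/2$ at each $\lambda\mid p$. Put $c=q^{1/2}(a/\bar a)^{1/n}$, and twist $\bv$ by the character which sends the geometric Frobenius of $\fq$ to $c$. The eigenvalues of the twist have weight one and are units away from $p$. By Theorem~\ref{thm:facts}(4), their slopes lie in $[0,1]$ at every place above $p$. So they are algebraic integers, and by Honda--Tate theory they are Frobenius eigenvalues of abelian varieties. This is (2).
\end{proof}

\section{Examples}\label{sec:examples}

We test the hypotheses of Theorem~\ref{thm:main} on Shimura varieties with good reduction at $p$. In each example we twist $\bv$ so that its determinant has finite order. None of these local systems comes from a curve. If one did, the universal abelian scheme would have finite geometric monodromy along a covering family of curves. It would then be isogenous to a constant one on finite covers of these curves, and no such curve meets the generic Newton stratum.

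\begin{example}[The rank of $G$]
Let $X$ be a Hilbert modular surface, with $p$ split in the real quadratic field. Let $\bv$ be the symmetric square of a rank two summand of the first cohomology of the universal abelian surface. Its generic slopes are $-1,0,1$, but its monodromy group has rank one. It has maximally unipotent monodromy at the cusps, so Case $1$ in the proof of Theorem~\ref{thm:mum} cannot be reduced to curves.
\end{example}

\begin{example}[The multiplicity]
Let $X$ be a Siegel modular threefold, and let $\bv$ be the primitive part of the second cohomology of the universal abelian surface. Its monodromy group is $\mathrm{SO}_5$ and its generic slopes are $-1,0,0,0,1$. Both nonzero gaps equal one, but the interior slope has multiplicity three.
\end{example}

\begin{example}[The size of the gaps]
Let $X$ be a Picard modular surface, with $p$ inert in the imaginary quadratic field. Let $\bv$ be a rank three summand of the first cohomology of the universal abelian threefold. Its connected monodromy group is $\SL_3$ and its generic slopes are $-\frac12,0,\frac12$. The slopes are distinct, but neither gap equals one. This is an instance of the second alternative of Theorem~\ref{thm:three}.
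\end{example}

\end{document}
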